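\documentclass{amsart}
\usepackage[margin=1.3in,letterpaper]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\SSS}{\mathbb S}
\newcommand{\XX}{\mathbb X}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\BB}{\mathbf B}
\newcommand{\tf}{\tilde f}
\newcommand{\tF}{\tilde F}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
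\newtheorem{remark}{Remark}

\begin{document}
\title[Generic Global Rigidity of Submanifolds]{Generic Global Rigidity of Submanifolds in Euclidean, Complex and Pseudo-Euclidean Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theory of generic global rigidity from frameworks of graphs to submanifolds. We show that a generic $n$-dimensional submanifold of $d$-dimensional Euclidean space, and each of its connected open pieces, is determined up to congruence by its induced metric whenever $d<n(n+1)/2$. The bound is sharp: when $d\geq n(n+1)/2$, no generic analytic germ is determined by its metric. The earlier uniqueness theorems known to us reach codimension about $n$, while ours reaches codimension $n(n-1)/2-1$. The threshold is the same in complex space and in every pseudo-Euclidean space. We also prove the rigidity theorem in spherical and hyperbolic space.
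\end{abstract}

\maketitle

\section{Introduction}

Equilibrium stresses decide whether a generic framework of a graph is determined by its edge lengths~\cite{Con05,GHT10}. By passing to complex coordinates, Gortler and Thurston~\cite{GT14} showed that the graphs with this property are the same in Euclidean, complex, pseudo-Euclidean and hyperbolic space. A framework is a discrete model of an isometric immersion, and for immersions the question is much older. When does the induced metric of an $n$-dimensional submanifold of $d$-space determine it up to a rigid motion?

An immersion has $d$ components and a metric has $\binom{n+1}{2}$. Janet and Cartan~\cite{Jan26,Car27} proved that every analytic metric is locally realized in dimension $\binom{n+1}{2}$. Below this dimension the equations are overdetermined, and one expects a generic submanifold to be the only solution of its own equations. (See~\cite{GR70,Gro17} for this count and the questions around it.) Uniqueness has been proved only in much smaller codimension $r=d-n$. The Beez--Killing theorem treats $r=1$, and Allendoerfer's theorem~\cite{All39} applies when $3r\leq n$; see~\cite{DT19} for an account. The strongest general results we know are those of Berger, Bryant and Griffiths~\cite{BBG83}. For a general second fundamental form they prove uniqueness when $r\leq n$ and $n\geq 8$, with smaller ranges for smaller $n$. They also prove that the realizations depend on at most finitely many constants when $r\leq\binom{n-1}{2}$. These uniqueness proofs rest on the Gauss equations, which cannot cover the whole range. For a three-manifold in five-space there are $6$ Gauss equations, and the second fundamental form has $11$ parameters up to rotation.

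In this paper we show that the count gives the right answer. If $d<\binom{n+1}{2}$, then an open dense set of smooth maps of any $n$-manifold into $d$-space are globally rigid and infinitesimally rigid on every connected open subset (Theorem~\ref{thm:smooth}). A generic analytic germ is globally rigid iff $d<\binom{n+1}{2}$ (Theorem~\ref{thm:germ}). Both statements hold in Euclidean space, in complex space and in every signature. Below the threshold, the second fundamental form is generically given by rational expressions in the derivatives of the metric (Corollary~\ref{cor:egregium}). The rigidity theorem also holds in the curved space forms (Theorem~\ref{thm:curved}).

The method comes from the theory of frameworks. Connelly~\cite{Con05} observed that every stress of a generic framework is a stress of every equivalent framework. We apply his argument to Taylor polynomials of order $n^2+1$, and we handle all signatures at once over $\CC$, as in~\cite{GT14}. Counting dimensions of jet spaces is a familiar way to prove non-existence of immersions~\cite{GR70} and solvability of generic underdetermined systems~\cite{Gro86}. Our new step is to use such a count to show that there are enough stresses to force uniqueness.

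Our results are local in nature. They say nothing about closed manifolds when $d=\binom{n+1}{2}$, and so nothing about closed surfaces in three-space.

\section{Initial Definitions}

Throughout, $n\geq 2$ and $d>n$, and we set
\[
k:=n^2+1 .
\]

\begin{definition}
We follow the notation of~\cite{GT14} for the ambient spaces. On $\CC^d$ we use the bilinear form $\beta(x,y):=\sum_i x^iy^i$, with no conjugation. A \emph{pseudo-Euclidean space} $\SSS^d$ is $\RR^d$ with the form $\beta(x,y):=-\sum_{i\leq s}x^iy^i+\sum_{i>s}x^iy^i$, for some \emph{signature} $s$. Euclidean space $\EE^d$ is the case $s=0$. The symbol $\FF^d$ stands for any of these spaces.
\end{definition}

\begin{definition}
Let $M$ be a smooth $n$-manifold. A \emph{configuration} of $M$ in $\FF^d$ is a map $f:M\to\FF^d$ of class $C^{k+2}$. In local coordinates, subscripts on a map denote partial derivatives. The \emph{metric} of $f$ is
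\[
g_f:=\bigl(\beta(f_i,f_j)\bigr)_{ij}.
\]
Two configurations $f$ and $\tf$ are \emph{equivalent} if $g_f=g_{\tf}$. They are \emph{congruent} if $\tf=Af+b$, where $b$ is a constant vector and $A$ is a constant matrix preserving $\beta$.
\end{definition}

\begin{remark}
Some smoothness is needed, since by the Nash--Kuiper theorem no Euclidean immersion of a small ball with $d>n$ is rigid among $C^1$ maps (see~\cite{Gro86}). We do not claim that our value $k+2=n^2+3$ is the least possible.
\end{remark}

\begin{definition}
A configuration $f$ is \emph{globally rigid} if every configuration equivalent to it is congruent to it. It is \emph{infinitesimally rigid} if every $C^{k+2}$ map $v$ with $\beta(f_i,v_j)+\beta(f_j,v_i)=0$ for all $i,j$ has the form $v=Af+b$, with $A$ skew with respect to $\beta$. The same terms apply to germs at $0\in\RR^n$.
\end{definition}

\begin{definition}
A configuration is \emph{spanning} at a point if the vectors $f_i$ and $f_{ij}$ at that point together span $\FF^d$. This does not depend on the coordinates. It is spanning if it is so at every point.
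\end{definition}

\begin{definition}
Let $\OO:=\CC[[x_1,\dots,x_n]]$, with maximal ideal $\mm$. The space of \emph{$l$-jets} is $J^l:=(\OO/\mm^{l+1})^d$. We identify a jet with a polynomial map of degree at most $l$, and so with an element of $\OO^d$. We write $j^l_xf$ for the Taylor polynomial of order $l$ of $f$ at $x$.

A property holds for a \emph{general} point of an irreducible variety if it holds outside a proper algebraic subset. An analytic germ $(\RR^n,0)\to\FF^d$ is \emph{generic} if its Taylor coefficients are algebraically independent over $\QQ$.
\end{definition}

\section{Complex Generic Global Rigidity}
\label{sec:complex}

In this section we assume $d<\binom{n+1}{2}$. So $n\geq3$, and the codimension $r:=d-n$ is at most $\binom n2-1$. All of our rigidity results will follow from the next theorem and its proof.

\begin{theorem}
\label{thm:complex}
There is a non-zero polynomial $\Delta$ on $J^k$, with rational coefficients, that has the following property. Let $U\subset\RR^n$ be open and connected, and let $f$ be a configuration of $U$ in $\CC^d$ with $\Delta(j^k_xf)\neq0$ for all $x\in U$. Then $f$ is spanning and globally rigid.
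\end{theorem}

We first show that at each point an equivalent configuration agrees to second order with an affine image of $f$. We then show that this affine map does not depend on the point.

\subsection{The rigidity operator}

Let $\Mat$ and $\Sym$ be the spaces of all, and of symmetric, complex $n$ by $n$ matrices. We write $\Mat(\OO)$ and $\Sym(\OO)$ when the entries lie in $\OO$.

\begin{definition}
We call $f\in\OO^d$ \emph{non-degenerate} if $g_f(0)$ is invertible. In that case $\OO^d$ is the orthogonal direct sum of the module spanned by $f_1,\dots,f_n$ and a free module $\NN$ of \emph{normal fields}, of rank $r$. We write
\begin{equation}
\label{eq:gauss}
f_{ij}=\sum_p\Gamma_{ij}^pf_p+h_{ij},\qquad h_{ij}\in\NN .
\end{equation}
The Christoffel symbols $\Gamma^p_{ij}$ depend only on $g_f$ and its first derivatives, and $h$ is the second fundamental form. Define
\[
\HH_f:=\bigl\{(\beta(h_{ij},\nu))_{ij}:\nu\in\NN\bigr\}\subset\Sym(\OO),
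\]
and let $H_f\subset\Sym$ be the space of values at $0$ of the elements of $\HH_f$.
\end{definition}

If $f$ is also spanning at $0$, then the map $\NN\to\Sym(\OO)$ defining $\HH_f$ is injective modulo $\mm$. So $\dim H_f=r$, and the quotients of $\Sym(\OO)$ and $\Mat(\OO)$ by $\HH_f$ are free modules.

\begin{definition}
For $f,v\in\OO^d$ and $\xi\in\OO^n$, define
\[
(P_fv)_{ij}:=\beta(f_i,v_j),\qquad L_fv:=P_fv+(P_fv)^t,\qquad
(\nabla\xi)_{ij}:=\partial_j\xi_i-\sum_p\Gamma^p_{ij}\xi_p ,
\]
where the last definition requires $f$ to be non-degenerate.
\end{definition}

The operator $L_f$ is the derivative of $f\mapsto g_f$, and it plays the role of the rigidity matrix. A linear functional that vanishes on its image is the analogue of an equilibrium stress.

\begin{lemma}
\label{lem:image}
If $f$ is non-degenerate, then
\[
\im P_f=\im\nabla+\HH_f,\qquad \im L_f=\im(\nabla+\nabla^t)+\HH_f .
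\]
\end{lemma}
\begin{proof}
Given $v$, put $\xi_i:=\beta(f_i,v)$ and let $\nu$ be the normal part of $v$. The map $v\mapsto(\xi,\nu)$ is a bijection onto $\OO^n\times\NN$. From Equation~\eqref{eq:gauss},
\[
\beta(f_i,v_j)=\partial_j\xi_i-\beta(f_{ij},v)=(\nabla\xi)_{ij}-\beta(h_{ij},\nu).\qedhere
\]
\end{proof}

\subsection{Two dimension counts}

For $\zeta,\eta\in\CC^n$, let $\zeta\cdot\eta\in\Sym$ be the matrix with entries $\zeta_i\eta_j+\zeta_j\eta_i$. The next lemma is where the bound on $d$ is needed.

\begin{lemma}
\label{lem:quadrics}
A general subspace $H\subset\Sym$ of dimension $r$ has the following property. For every $w\in\Sym$, and then for a general $\zeta\in\CC^n$,
\begin{equation}
\label{eq:nonchar}
\zeta\cdot\eta\in H+\CC w\quad\text{implies}\quad\eta=0 .
\end{equation}
\end{lemma}
\begin{proof}
View $\zeta\cdot\eta$ as a product of two linear forms. By unique factorization, $(\zeta,\eta)\mapsto\zeta\cdot\eta$ defines a morphism $\PP^{n-1}\times\PP^{n-1}\to\PP(\Sym)$ with finite fibers. Its image $R$ is a projective variety of dimension $2n-2$. The codimension of $H$ is $\binom{n+1}{2}-r\geq n+1$. So for a general $H$,
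\[
\dim\bigl(R\cap\PP(H)\bigr)\leq n-3 .
\]
Fix such an $H$ and any $w$. The points $\zeta\in\PP^{n-1}$ at which~\eqref{eq:nonchar} fails form a closed set, since they are the projection of a closed subset of $\PP^{n-1}\times\PP^{n-1}$. If they filled $\PP^{n-1}$, then $R\cap\PP(H+\CC w)$ would have dimension at least $n-1$. As $H$ has codimension at most one in $H+\CC w$, the set $R\cap\PP(H)$ would then have dimension at least $n-2$, a contradiction.
\end{proof}

\begin{definition}
A jet $f\in J^k$ is \emph{admissible} if it is non-degenerate, it is spanning at $0$, and $H_f$ has the property in Lemma~\ref{lem:quadrics}.
\end{definition}

A general jet is admissible. Indeed, $f\mapsto H_f$ is a morphism from a non-empty open subset of $J^k$ to the Grassmannian. It is surjective, as one sees from the maps $f=(x,q^1(x),\dots,q^r(x))$ with the $q^\alpha$ independent quadratic forms.

Our second count says that $n$ unknown functions cannot imitate $n+1$ of them to order $n^2$.

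\begin{lemma}
\label{lem:count}
Let $f$ be admissible, and let $E$ be $\Sym$ or $\Mat$. Let $D:\OO^{n+1}\to E(\OO)$ be an operator $Dy=\sum_iC_i\partial_iy+C_0y$, where the $C_i$ are $\OO$-linear. Suppose that for some $\zeta\in\CC^n$ the \emph{symbol}
\[
\sum_{i=1}^n\zeta_iC_i(0):\ \CC^{n+1}\to E/H_f
\]
is injective. Then
\[
D(\OO^{n+1})\not\subset D(\OO^n\times 0)+\HH_f+\mm^kE(\OO).
\]
\end{lemma}
\begin{proof}
After a linear change of the variables $x$, we may take $\zeta=(1,0,\dots,0)$. The module $E(\OO)/\HH_f$ is free, and its reduction modulo $\mm$ is $E/H_f$. So there is an $\OO$-linear map $\pi:E(\OO)\to\OO^{n+1}$ that vanishes on $\HH_f$ and makes $\pi C_1$ invertible.

For any $z\in\OO^{n+1}$, the equation $\pi Dy=z$ can be written as
\[
\partial_1y=(\pi C_1)^{-1}\Bigl(z-\sum_{i>1}\pi C_i\partial_iy-\pi C_0y\Bigr).
\]
Expanding $y$ in powers of $x_1$ and solving for one coefficient at a time, we obtain a formal solution. Thus $\pi D$ is onto.

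Suppose the inclusion in the statement held. Then $\xi\mapsto\pi D(\xi,0)$ would map $\OO^n$ onto $(\OO/\mm^k)^{n+1}$. As $D$ has order one, this map factors through $(\OO/\mm^{k+1})^n$. Comparing dimensions,
\[
(n+1)\binom{n+k-1}{n}\leq n\binom{n+k}{n}.
\]
This says that $(n+1)k\leq n(n+k)$, that is, $k\leq n^2$. But $k=n^2+1$.
\end{proof}

\subsection{Second derivatives}

\begin{definition}
The \emph{measurement map} $\mu:J^k\to\Sym(\OO/\mm^k)$ sends $f$ to $g_f$ modulo $\mm^k$.
\end{definition}

\begin{proposition}
\label{prop:second}
A general $f\in J^k$ has the following property. For every $\tf\in J^k$ with $\mu(\tf)=\mu(f)$ there is a matrix $A$ such that, for all $i,j$,
\[
\tf_i(0)=Af_i(0),\qquad \tf_{ij}(0)=Af_{ij}(0).
\]
\end{proposition}
\begin{proof}
The image of the differential of $\mu$ at $f$ is the image of $L_f$ modulo $\mm^k$. So, by Lemma~\ref{lem:connelly} below, for a general $f$ and every $\tf$ in the same fiber,
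\begin{equation}
\label{eq:stress}
\im L_{\tf}\subset\im L_f+\mm^k\Sym(\OO).
\end{equation}
We may also assume that $f$ is admissible. Then $\tf$ is non-degenerate, and it has the same Christoffel symbols as $f$ at $0$.

We claim that $H_{\tf}\subset H_f$. Suppose instead that $w\in\HH_{\tf}$ and $w(0)\notin H_f$. By Lemma~\ref{lem:image}, every multiple of $w$ by an element of $\OO$ lies in $\im L_{\tf}$. Consider
\[
D(\xi,\phi):=\nabla\xi+(\nabla\xi)^t+(\partial_1\phi)\,w,\qquad(\xi,\phi)\in\OO^n\times\OO,
\]
where $\nabla$ is the operator belonging to $f$. By~\eqref{eq:stress} and Lemma~\ref{lem:image}, the image of $D$ lies in $D(\OO^n\times0)+\HH_f+\mm^k\Sym(\OO)$.

Choose $\zeta$ with $\zeta_1\neq0$ that satisfies~\eqref{eq:nonchar} for $H_f$ and $w(0)$. The symbol of $D$ at $\zeta$ is
\[
(\eta,\lambda)\mapsto\zeta\cdot\eta+\lambda\zeta_1w(0).
\]
If this lies in $H_f$, then $\eta=0$ by~\eqref{eq:nonchar}, and then $\lambda=0$ since $w(0)\notin H_f$. So the symbol is injective. This contradicts Lemma~\ref{lem:count} and proves the claim.

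Now let $u$ be one coordinate of $\tf$, and evaluate everything at $0$. By Equation~\eqref{eq:gauss} for $\tf$, the matrix $(u_{ij}-\sum_p\Gamma^p_{ij}u_p)$ lies in $H_{\tf}$, and hence in $H_f$. So it equals $(\beta(h_{ij},\nu))$ for some vector $\nu$ normal to $f$. Let $\tau$ be the vector tangent to $f$ with $\beta(\tau,f_i)=u_i$ for all $i$. Then $c:=\tau+\nu$ satisfies $\beta(c,f_i)=u_i$ and $\beta(c,f_{ij})=u_{ij}$. These vectors $c$, one for each coordinate of $\tf$, are the rows of $A$.
\end{proof}

\subsection{Constancy of the affine map}

\begin{proposition}
\label{prop:constant}
A general $f\in J^k$ has the following property. If $c\in J^k$ and $P_fc\equiv0$ modulo $\mm^k$, then $c_j(0)=0$ for all $j$.
\end{proposition}
\begin{proof}
Reduction modulo $\mm^k$ turns $P_f$ into a linear map $J^k\to\Mat(\OO/\mm^k)$ that depends linearly on $f$. Take $f$ admissible and such that this map has the largest possible rank. Let $c$ be in its kernel. By Lemma~\ref{lem:pencil} below, $P_vc\in\im P_f+\mm^k\Mat(\OO)$ for every $v\in\OO^d$.

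Let $u$ be one coordinate of $c$. Take $v$ to have $\phi\in\OO$ in that coordinate and $0$ in the others. Then $(P_vc)_{ij}=\phi_iu_j$. So, by Lemma~\ref{lem:image}, the operator
\[
D(\xi,\phi):=\nabla\xi+(\phi_iu_j)_{ij}
\]
has its image in $D(\OO^n\times0)+\HH_f+\mm^k\Mat(\OO)$.

Suppose that $\theta:=(u_1(0),\dots,u_n(0))$ is not zero. Choose $\zeta$, not proportional to $\theta$, that satisfies~\eqref{eq:nonchar} for $H_f$ and $w=0$. The symbol of $D$ at $\zeta$ sends $(\eta,\lambda)$ to the matrix
\[
T:=(\eta_i\zeta_j+\lambda\zeta_i\theta_j)_{ij}.
\]
Suppose $T\in H_f$. Then $T$ is symmetric, so $\zeta\cdot(\eta+\lambda\theta)=T+T^t\in H_f$, and therefore $\eta=-\lambda\theta$. Now $T=\lambda(\zeta_i\theta_j-\theta_i\zeta_j)_{ij}$ is also skew, so it vanishes. Hence $\lambda=0$ and $\eta=0$. Again the symbol is injective, contradicting Lemma~\ref{lem:count}.
\end{proof}

We can now put the two steps together.

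\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Consider the jets that are not spanning at $0$, or that lack the property in Proposition~\ref{prop:second} or the one in Proposition~\ref{prop:constant}. By quantifier elimination~\cite[Chapter 1]{BPR}, they form a constructible set defined over $\QQ$. We have shown that this set is not Zariski dense. Let $\Delta$ be a non-zero polynomial over $\QQ$ that vanishes on it.

Let $f$ be as in the theorem, and let $\tf$ be equivalent to $f$. Then $f$ is spanning. Proposition~\ref{prop:second}, applied at each $x\in U$, gives a matrix $A(x)$ with
\begin{equation}
\label{eq:A}
\tf_i=Af_i,\qquad\tf_{ij}=Af_{ij}.
\end{equation}
Locally we can choose $d$ of the vectors $f_i,f_{ij}$ that form an invertible matrix $\BB$. Then $A=\tilde\BB\BB^{-1}$, where $\tilde\BB$ is made of the corresponding derivatives of $\tf$. So $A$ is unique and of class $C^k$.

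Differentiate the first equation in~\eqref{eq:A} and subtract the second. We get $(\partial_jA)f_i=0$. Thus each row $c$ of $A$ satisfies $\beta(f_i,c_j)=0$ on $U$. Proposition~\ref{prop:constant}, applied to $j^k_xf$ and $j^k_xc$, shows that the first derivatives of $c$ vanish at every $x$. So $A$ is constant and $\tf=Af+b$.

Finally, the form $\gamma(y,z):=\beta(Ay,Az)-\beta(y,z)$ satisfies $\gamma(f_i,f_j)=0$. By Lemma~\ref{lem:conic} it is zero, so $A$ preserves $\beta$.
\end{proof}

\subsection{The second fundamental form is intrinsic}

The Gauss equations express certain combinations of the products $\beta(h_{ij},h_{pq})$ in terms of the metric. Generically, each single product can be so expressed.

\begin{corollary}
\label{cor:egregium}
There is an integer $l$ such that, for a general $f\in J^l$, each number $\beta(h_{ij},h_{pq})(0)$ is given by a fixed rational function of the Taylor coefficients of $g_f$ of order less than $l$.
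\end{corollary}
\begin{proof}
We first check that Theorem~\ref{thm:complex} holds for formal series. On the set $\Delta\neq0$, each of Propositions~\ref{prop:second} and~\ref{prop:constant} says that certain polynomial equations imply certain others. (The existence of $A$ is the vanishing of some minors.) By the Nullstellensatz these implications remain valid over the fraction field of $\OO$. Let $f,\tf\in\OO^d$ have the same metric, with $\Delta(j^k_0f)\neq0$. Apply the implications to the jets whose coordinates are the series $\partial^\alpha f/\alpha!$ and $\partial^\alpha\tf/\alpha!$. The proof of Theorem~\ref{thm:complex} then goes through unchanged, and $f$ and $\tf$ are congruent.

Let $G(f):=\beta(f_{ij},f_{pq})(0)$, which is invariant under congruence. We have just shown that the countable system of equations
\[
g_f=g_{\tf},\qquad y\,\Delta(j^k_0f)=1,\qquad z\,\bigl(G(f)-G(\tf)\bigr)=1,
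\]
in the unknowns $y$, $z$ and the coefficients of $f$ and $\tf$, has no complex solution. By the Nullstellensatz in countably many variables~\cite{Lan52}, some finite subsystem has none. So for some $l\geq k$, on the open set $\Delta\neq0$ of $J^l$, the function $G$ is constant on the fibers of $f\mapsto g_f\bmod\mm^l$. In characteristic zero this makes $G$ a rational function of $g_f\bmod\mm^l$. By Equation~\eqref{eq:gauss}, $G$ differs from $\beta(h_{ij},h_{pq})(0)$ by a rational function of the metric and its first derivatives.
\end{proof}

\section{Pseudo-Euclidean Generic Global Rigidity: Results}

We now allow all of the ambient spaces, including $\EE^d$. For germs we have a complete characterization.

\begin{theorem}
\label{thm:germ}
A generic analytic germ $(\RR^n,0)\to\FF^d$ is globally rigid iff $d<\binom{n+1}{2}$.
\end{theorem}

In particular, global rigidity of analytic germs is a generic property in every signature. (For graphs this is the question raised in~\cite{GT14}, which we do not address here.) For smooth maps of an arbitrary manifold we have the following.

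\begin{theorem}
\label{thm:smooth}
Let $M$ be a smooth $n$-manifold and let $d<\binom{n+1}{2}$. There is a set of smooth maps $f:M\to\FF^d$, open and dense in the Whitney $C^\infty$ topology, with the following properties on every non-empty connected open set $U\subset M$.
\begin{enumerate}
\item The restriction $f|_U$ is globally rigid.
\item The restriction $f|_U$ is infinitesimally rigid.
\item If $\FF^d$ is real, then no configuration of $U$ in a pseudo-Euclidean space of smaller dimension, or of dimension $d$ and a different signature, has the metric $g_f$.
\end{enumerate}
\end{theorem}

Immersions and closed embeddings form open sets of maps, so the conclusions also hold on an open dense subset of each of these classes.

\section{$\Leftarrow$ of Theorem~\ref{thm:germ}}

The passage from complex to real spaces is the one used in~\cite{GT14}.

\begin{definition}
For a configuration $f$ in $\SSS^d$, let $f_\CC$ be the configuration in $\CC^d$ obtained by multiplying the first $s$ coordinates by $\sqrt{-1}$. It has the same metric as $f$. If $f$ is already complex, put $f_\CC:=f$. We call $f$ \emph{regular} at $x$, in given local coordinates, if $\Delta(j^k_xf_\CC)\neq0$.
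\end{definition}

\begin{lemma}
\label{lem:real}
Let $d<\binom{n+1}{2}$, and let $f$ be a configuration in $\SSS^d$ that is regular at each point of a connected open set $U\subset\RR^n$. Let $\tf$ be a configuration of $U$ with the same metric, in a pseudo-Euclidean space of dimension $d'\leq d$. Then $d'=d$, the signatures agree, and $\tf$ is congruent to $f$.
\end{lemma}
\begin{proof}
Append $d-d'$ zero coordinates to $\tf_\CC$. By Theorem~\ref{thm:complex}, the result is congruent to $f_\CC$, so it is spanning and $d'=d$. Undoing the multiplications by $\sqrt{-1}$, we get $\tf=Af+b$, where $A$ carries the form of the first space to that of the second. The formula $A=\tilde\BB\BB^{-1}$ shows that $A$ is real, and hence so is $b$. The signatures agree by Sylvester's law of inertia.
\end{proof}

\begin{proof}[Proof of this direction]
In the real case, $\Delta(j^k_0f_\CC)$ is a non-zero polynomial over $\QQ(\sqrt{-1})$ in the Taylor coefficients of $f$. Its product with its conjugate polynomial is non-zero and has rational coefficients. So a generic germ, real or complex, is regular at $0$, and hence on a small ball around $0$. Now apply Lemma~\ref{lem:real} or Theorem~\ref{thm:complex}.
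\end{proof}

\section{$\Rightarrow$ of Theorem~\ref{thm:germ}}

Suppose $d\geq\binom{n+1}{2}$. This direction uses Janet's classical extension argument~\cite{Jan26}, which we include to show that it works for every $\beta$. We keep a hypersurface fixed and reflect the transverse derivative.

\begin{proof}
Write $t:=x_n$, and let the indices $a\leq b$ run over $1,\dots,n-1$. A generic germ $f$ has the following three properties at $0$, since each says that some non-zero polynomial over $\QQ$ does not vanish.
\begin{itemize}
\item The $\binom{n+1}{2}$ vectors $f_t,f_a,f_{ab}$ are linearly independent.
\item The form $\beta$ is non-degenerate on the span $W$ of the $f_a$ and $f_{ab}$.
\item The vectors $\partial_1f,\partial_1^2f,\dots,\partial_1^df$ are linearly independent.
\end{itemize}
Along $t=0$, let $\rho$ be the orthogonal map that is $+1$ on $W$ and $-1$ on $W^\perp$. We look for $\tf$ with the initial data
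\[
\tf=f,\qquad\tf_t=\rho f_t\qquad\text{on }t=0 .
\]
Since $f_t\notin W$, we have $\rho f_t\notin W$ and $\rho f_t\neq f_t$.

Direct differentiation shows that any map $\tf$, with metric $G$, satisfies
\begin{align*}
2\beta(\tf_{tt},\tf_t)&=\partial_tG_{tt},\\
2\beta(\tf_{tt},\tf_a)&=2\partial_tG_{ta}-\partial_aG_{tt},\\
2\beta(\tf_{tt},\tf_{ab})&=2\beta(\tf_{ta},\tf_{tb})+\partial_t\partial_aG_{tb}+\partial_t\partial_bG_{ta}-\partial_t^2G_{ab}-\partial_a\partial_bG_{tt}.
\end{align*}
Replace $G$ by $g_f$ on the right, and regard the result as a linear system for $\tf_{tt}$. Near the initial data it has full row rank. Choose an invertible maximal minor and set the remaining coordinates of $\tf_{tt}$ to zero. This expresses $\tf_{tt}$ as an analytic function of $x$, $\tf_t$, $\tf_a$, $\tf_{ab}$ and $\tf_{ta}$. The Cauchy--Kovalevskaya theorem gives an analytic solution $\tf$ with values in $\FF^d$.

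Let $e:=g_{\tf}-g_f$. Since $\rho$ is orthogonal and fixes $W$, we have $e=0$ on $t=0$. There we also have
\[
\partial_te_{ab}=\partial_ae_{tb}+\partial_be_{ta}-2\beta(\rho f_t-f_t,f_{ab})=0 .
\]
Comparing the identities with the equations we solved gives, in turn, $\partial_te_{tt}=0$, then $\partial_te_{ta}=0$, and then $\partial_t^2e_{ab}=0$. So $e=0$, and $\tf$ is equivalent to $f$.

A congruence taking $f$ to $\tf$ would fix the curve $f(x_1,0,\dots,0)$ pointwise. By the third property it would be the identity. But $\tf_t(0)\neq f_t(0)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:smooth}}
\label{sec:smooth}

A generic smooth map may fail to be regular along a hypersurface of $M$. We have to exclude the possibility that the two sides are moved by different congruences.

\begin{proof}
Cover $M$ by the interiors of a locally finite family of compact coordinate balls. In each chart consider two algebraic sets of $k$-jets: those that are not regular, and those that are not spanning. The first has positive codimension. The second is the set where a $d$ by $n+\binom{n+1}{2}$ matrix has rank less than $d$, so its codimension is at least
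\[
n+\tbinom{n+1}{2}-d+1\geq n+2 .
\]
By Lemma~\ref{lem:thom}, there is an open dense set of maps $f$ that are spanning everywhere and regular on a dense open subset of the interior of each ball. Fix such an $f$, and let $U$ be open and connected.

Statement (3) follows from Lemma~\ref{lem:real}, applied near one regular point of $U$.

For (1), let $\tf$ be equivalent to $f$ on $U$. By Theorem~\ref{thm:complex} or Lemma~\ref{lem:real}, $\tf$ is an affine image of $f$ near every regular point. By Lemma~\ref{lem:glue}, $\tf=Af+b$ on all of $U$. By Lemma~\ref{lem:conic}, $A$ preserves $\beta$.

For (2), we use the averaging principle, as in~\cite[Section 6]{GT14}. Suppose $\beta(f_i,v_j)+\beta(f_j,v_i)=0$ on $U$. Then $f+\epsilon v$ and $f-\epsilon v$ are equivalent for every $\epsilon$. On a small ball around a regular point of $f$, the configuration $f+\epsilon v$ is regular for all small $\epsilon$. So on this ball
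\[
f-\epsilon v=A_\epsilon(f+\epsilon v)+b_\epsilon .
\]
As $f$ is spanning, $A_\epsilon\to I$ when $\epsilon\to0$. Thus $I+A_\epsilon$ is invertible for some $\epsilon\neq0$, and solving for $v$ shows that $v$ is an affine image of $f$ on the ball. By Lemma~\ref{lem:glue}, $v=Af+b$ on $U$. Lemma~\ref{lem:conic}, applied to $\gamma(y,z):=\beta(Ay,z)+\beta(y,Az)$, shows that $A$ is skew.
\end{proof}

\section{Extension to Hyperbolic and Spherical Space}

Let $\XX^d$ be a connected component of $\{x\in\SSS^{d+1}:\beta(x,x)=\kappa\}$, where $\kappa=\pm1$. This includes the sphere and hyperbolic, de Sitter and anti-de Sitter space.

\begin{theorem}
\label{thm:curved}
Let $M$ be a smooth $n$-manifold and let $d<\binom{n+1}{2}$. There is an open dense set of smooth maps $F:M\to\XX^d$ with the following property. If $U\subset M$ is open and connected, and $\tF:U\to\XX^d$ is a $C^{k+2}$ map with the same metric as $F$, then $\tF=AF$ on $U$ for some $A$ preserving $\beta$.
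\end{theorem}

\begin{proof}
Multiplying suitable coordinates by $\sqrt{-1}$ places $\XX^d$ in the complex quadric $Q:=\{\beta(x,x)=1\}\subset\CC^{d+1}$, and multiplies all metrics by $\kappa$. Let $J_Q$ be the variety of $k$-jets of maps into $Q$. It is smooth and irreducible, being an iterated affine bundle over $Q$. We represent a jet by a formal map $F$ into $Q$, obtained by dividing its Taylor polynomial by its length. Here we call $F$ spanning if $F$, the $F_i$ and the $F_{ij}$ span $(d+1)$-space.

\emph{Second derivatives.} For non-degenerate $F$, Equation~\eqref{eq:gauss} becomes
\[
F_{ij}=\sum_p\Gamma^p_{ij}F_p-(g_F)_{ij}F+h_{ij},
\]
with $h_{ij}$ orthogonal to $F$ and the $F_p$. Define $\HH_F$ and $H_F$ from $h$ as before. The tangent vectors to $J_Q$ at $F$ are the jets of the $v\in\OO^{d+1}$ with $\beta(v,F)=0$. For these $v$ the extra term drops out, so Lemma~\ref{lem:image} holds for $L_F$ restricted to them. Every $r$-dimensional subspace of $\Sym$ occurs as $H_F$, as one sees by normalizing $(1,x,q^1(x),\dots,q^r(x))$. So the proof of the claim in Proposition~\ref{prop:second} applies. For a general $F\in J_Q$, every $\tF\in J_Q$ with the same metric modulo $\mm^k$ has $H_{\tF}\subset H_F$.

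Thus each coordinate $u$ of $\tF$ satisfies, at $0$,
\[
u_{ij}-\sum_p\Gamma^p_{ij}u_p+(g_F)_{ij}u=\beta(h_{ij},\nu)
\]
for some normal vector $\nu$. With $\tau$ tangent and $\beta(\tau,F_i)=u_i$, the vector $c:=uF+\tau+\nu$ satisfies
\begin{equation}
\label{eq:cone}
u=\beta(c,F),\qquad u_i=\beta(c,F_i),\qquad u_{ij}=\beta(c,F_{ij}).
\end{equation}

\emph{Constancy.} Where the first coordinate $F^0$ is not zero, write $F=F^0\,(1,f)$. The central projection $F\mapsto f$ is a local isomorphism from this part of $Q$ to $\CC^d$. So a general $F\in J_Q$ has $F^0(0)\neq0$ and $\Delta(j^k_0f)\neq0$, and is in particular spanning. Call a jet regular if it is general in this sense and in the sense of the previous step.

Let $F$ be regular on a connected open set, and let $\tF$ have the same metric. For each coordinate $u$ of $\tF$, Equation~\eqref{eq:cone} defines a $C^k$ function $c=(c^0,\hat c)$. Differentiating~\eqref{eq:cone} gives $\beta(c_j,F)=0$ and $\beta(c_j,F_i)=0$. In terms of $f$, these equations say that
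\[
c^0_j+\beta(\hat c_j,f)=0,\qquad\beta(f_i,\hat c_j)=0 .
\]
By Proposition~\ref{prop:constant}, $\hat c$ is constant, and then so is $c^0$. Hence $\tF=AF$ with $A$ constant.

\emph{Conclusion.} The jets of maps into $\XX^d$ are Zariski dense in $J_Q$, so the non-regular ones lie in a closed semi-algebraic set of positive codimension. The non-spanning jets have codimension at least $n+2$, by central projection. As in Section~\ref{sec:smooth}, an open dense set of maps $F$ are spanning everywhere and regular on a dense set. The argument of Lemma~\ref{lem:glue}, with $F$ allowed among the columns of $\BB$, gives $\tF=AF$ on $U$, with $A$ real in the original coordinates.

The form $\gamma(y,z):=\beta(Ay,Az)-\beta(y,z)$ has $\gamma(F,F)=0$ and $\gamma(F_i,F_j)=0$. Differentiating the first identity twice gives $\gamma(F,F_i)=0$ and $\gamma(F,F_{ij})=0$. So $F$ lies in the kernel of $\gamma$ at every point. Then its derivatives do too, and $\gamma=0$.
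\end{proof}

\section{Algebraic Geometry and Transversality Background}

The first lemma is the geometric form of Connelly's argument~\cite{Con05}. See also~\cite{GHT10} and, for complex frameworks, \cite{Gar23}.

\begin{lemma}
\label{lem:connelly}
Let $V$ be a smooth irreducible complex variety and $\mu:V\to\CC^N$ a morphism. For a general $x\in V$, every $\tilde x$ with $\mu(\tilde x)=\mu(x)$ satisfies $\im d\mu_{\tilde x}\subset\im d\mu_x$.
\end{lemma}
\begin{proof}
Let $Y$ be the Zariski closure of $\mu(V)$. By generic smoothness~\cite[Section III.10]{Har77}, for a general $x$ the point $\mu(x)$ is smooth on $Y$, and $d\mu_x$ maps onto $T_{\mu(x)}Y$. Since $\mu$ takes values in $Y$, the image of $d\mu_{\tilde x}$ lies in the same tangent space.
\end{proof}

\begin{lemma}
\label{lem:pencil}
Let $P_f$ be a linear map between finite dimensional spaces that depends linearly on a parameter $f$. If $P_f$ has the largest rank in this family, then $P_v(\ker P_f)\subset\im P_f$ for all $v$.
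\end{lemma}
\begin{proof}
Choose $y_1,\dots,y_m$ whose images form a basis of $\im P_f$. Suppose $P_fc=0$ and $P_vc\notin\im P_f$. For small $t\neq0$, the vectors $P_{f+tv}y_i$ and $P_vc=t^{-1}P_{f+tv}c$ are independent. So $P_{f+tv}$ has rank greater than $m$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:thom}
Let $X$ be $\FF^d$ or $\XX^d$, and let $\{K_\alpha\}$ be a locally finite family of compact coordinate balls in $M$. Let $\Sigma$ and $\Sigma'$ be closed semi-algebraic sets of $k$-jets of maps $(\RR^n,0)\to X$, of real codimension at least $1$ and at least $n+1$ respectively. There is an open dense set of smooth maps $f:M\to X$ such that, in each $K_\alpha$, the jet $j^k_xf$ never lies in $\Sigma'$ and lies in $\Sigma$ only for a nowhere dense set of $x$.
\end{lemma}
\begin{proof}
Choose finite Whitney stratifications of $\Sigma$ and $\Sigma'$, and require that $x\mapsto j^k_xf$ be transverse to every stratum at each point of each $K_\alpha$. This condition is dense by Thom's jet transversality theorem~\cite[Chapter II]{GG73}. It is open because the stratified sets are closed and Whitney regular~\cite[Part I, Section 1.3]{GM88}, and the family is locally finite. A transverse map misses $\Sigma'$. The preimage of $\Sigma$ is closed and is covered by finitely many submanifolds of positive codimension.
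\end{proof}

\section{Congruence}

The first lemma here is the counterpart of the fact, used in~\cite{Con05}, that the edge directions of a generic framework of large enough minimum degree do not lie on a conic at infinity.

\begin{lemma}
\label{lem:conic}
Let $f$ be a spanning configuration of a non-empty open set, and let $\gamma$ be a constant symmetric bilinear form on $\FF^d$. If $\gamma(f_i,f_j)=0$ for all $i,j$, then $\gamma=0$.
\end{lemma}
\begin{proof}
The array $T_{ijp}:=\gamma(f_{ij},f_p)$ is symmetric in $i,j$. Differentiating $\gamma(f_j,f_p)=0$ shows that it is skew in $j,p$. Such an array is zero. Since $f$ is spanning, each $f_p$ lies in the kernel of $\gamma$. Differentiating, so does each $f_{ip}$. These vectors span, so $\gamma=0$.
\end{proof}

\begin{lemma}
\label{lem:glue}
Let $f$ and $\tf$ be configurations of a connected manifold $U$, with $f$ spanning. Suppose that each point of a dense subset of $U$ has a neighborhood on which $\tf$ is an affine image of $f$. Then $\tf$ is an affine image of $f$ on $U$.
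\end{lemma}
\begin{proof}
On a small ball around any point, choose $d$ of the vectors $f_i,f_{ij}$ forming an invertible matrix $\BB$. Let $\tilde\BB$ consist of the corresponding derivatives of $\tf$, and put $A:=\tilde\BB\BB^{-1}$. This is a $C^1$ function. On any open set where $\tf$ is an affine image of $f$, it equals the linear part of the affine map. So its derivative vanishes on a dense set, and $A$ is constant on the ball. Likewise $\tf-Af$ is constant on the ball. The affine maps found on overlapping balls agree, because $f$ is spanning. As $U$ is connected, they are all the same.
\end{proof}

\end{document}
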